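\documentclass[11pt,twoside,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Bnd}{Bnd}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Todd}{Todd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\BSS}{\mathbf{BSS}}
\numberwithin{equation}{section}

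\begin{document}
\title[Boundedness of semistability]{Boundedness of semistability and the Hodge index property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the polynomials in ample divisor classes which define a bounded semistability condition for pure sheaves on every smooth projective variety. In all dimensions and characteristics they are characterized by a Hodge index inequality on a product of projective lines. We deduce finite type moduli stacks and a locally finite chamber structure over an open set containing all products of real ample classes. We also show that multi-Gieseker semistability is in general unbounded and has no chamber structure, even for torsion-free sheaves.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The construction of a moduli space of sheaves starts with a boundedness theorem. For sheaves which are semistable with respect to an ample line bundle this theorem is due to Maruyama \cite{Mar81} and Simpson \cite{Sim94} in characteristic zero and to Langer \cite{Lan04} in general. To compare the moduli spaces attached to different polarizations one needs boundedness to persist when the polarization moves in a compact set. On surfaces this leads to a chamber structure on the ample cone \cite{MW97}. In higher dimensions the walls in the ample cone behave badly \cite{Sch00}, and other parameters were introduced: curve classes by Greb and Toma \cite{GT17}, and weighted sums of Hilbert polynomials by Greb, Ross and Toma \cite{GRT16}, who called the resulting notion multi-Gieseker semistability.

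M\'egy, Pavel and Toma \cite{MPT} placed these notions in a common framework. Let $X$ be a smooth projective variety and let $\Amp^p(X)$ be the interior of its nef cone in codimension $p$. A system of classes $\alpha_p\in\Amp^p(X)$, $p\le d$, gives degree functions $\deg_{\alpha_p}(E)=\int_X\ch(E)\alpha_p\Todd_X$ and a semistability condition for $d$-dimensional sheaves, with slope $\deg_{\alpha_{d-1}}/\deg_{\alpha_d}$. They obtained proper good moduli spaces in characteristic zero, and a rational locally finite chamber structure. Both results are conditional on the following hypothesis, in which $\gamma$ is a numerical class and $K\subset\Amp^d(X)\times\Amp^{d-1}(X)$ is compact.

\smallskip
$\BSS(K,\gamma)$: the sheaves of class $\gamma$ which are slope-semistable for at least one point of $K$ form a bounded set.
\smallskip

The moduli spaces of \cite{GRT16} depend on a hypothesis of the same kind. For torsion-free sheaves it is verified there when the rank is at most two, the dimension at most three, or the Picard number at most two. Pavel, Ross and Toma proved boundedness for complex torsion-free sheaves when $\alpha_{d-1}$ is a Schur polynomial in K\"ahler classes \cite{PRT25}. For pure sheaves $\BSS$ is known when $d\le2$. For $d\ge3$ it is proved in \cite{PRT24} in characteristic zero for $\alpha_{d-1}=Lh_1\cdots h_{d-2}$, where the ample classes $h_i$ are fixed and rational and only $L$ moves. The case of positive characteristic is left open there.

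In all these examples $\alpha_{d-1}$ is a polynomial in ample divisor classes. In this paper we find exactly which polynomials give boundedness. Let $P(x_1,\ldots,x_m)$ be a non-zero form of degree $d-1$ with non-negative coefficients. We say that $P$ has the \emph{index property} if there is a non-zero form $R$ of degree $d-2$ with non-negative coefficients such that
\begin{equation}\label{eq:index}
D\cdot P(L_1,\ldots,L_m)=0\quad\Longrightarrow\quad D^2\cdot R(L_1,\ldots,L_m)\le0
\end{equation}
for all real ample classes $L_i$ and all real divisor classes $D$ on the single variety $(\P^1)^d$. Our main result, Theorem \ref{thm:main}, holds over any algebraically closed field.

\begin{quote}\emph{Slope-semistability with respect to $P(L_1,\ldots,L_m)$ is bounded for all $X$, all ample $L_i$ and all $\gamma$ if and only if $P$ has the index property. In that case boundedness is uniform on a neighbourhood of $P(L_1,\ldots,L_m)$ in $\Amp^{d-1}(X)$.}
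\end{quote}

The criterion is explicit. For forms with positive coefficients it is a finite system of linear matrix inequalities in $R$, and in two variables it is a bound on the largest eigenvalue of a tridiagonal matrix, Example \ref{ex:two}. It holds for monomials, for Schur polynomials and for all dually Lorentzian polynomials \cite{RSW}, and for others besides. Thus the results of \cite{MPT} become unconditional over a connected open set containing all products of real ample classes, Corollary \ref{cor:moduli}. On $(\P^N)^m$ with $N\ge d$ we obtain the exact locus where $\BSS$ holds locally, and it is also the exact locus where chamber structures exist, Theorem \ref{thm:locus}. The criterion fails for $x_1^{d-1}+x_2^{d-1}$ as soon as $d\ge3$, so the boundedness hypothesis of \cite{GRT16} is false in general, already on $\P^3\times\P^3$. It is false for torsion-free sheaves too, in every dimension at least five, Theorem \ref{thm:toric}.

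We study the index property in Section \ref{sec:index}. In Section \ref{sec:bog} we prove that on a product of projective spaces every Hodge--Riemann pair satisfies Bogomolov's inequality. These pairs and their relation to boundedness come from \cite{PRT25}. Section \ref{sec:bounded} contains the proof of boundedness. Its main idea is to embed $X$ in a product of projective spaces and to degenerate the support of a sheaf to a union of coordinate subvarieties, keeping semistability by Langton's theorem. This avoids restriction theorems and intersection theory on singular supports. In Section \ref{sec:unbounded} we construct unbounded sequences of stable sheaves when the index property fails. The last two sections draw the conclusions.

\section{Preliminaries}\label{sec:prelim}

We work over an algebraically closed field of arbitrary characteristic and fix an integer $d\ge2$. Let $X$ be a smooth projective variety of dimension at least $d$, with a very ample line bundle $\cO(1)$ of class $h$.

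\subsection{Degrees and minimal slopes}
We write $N^p(X)$ and $N_p(X)$ for the real numerical groups in codimension $p$ and in dimension $p$, and we fix norms on them. A class in $N_p(X)$ is \emph{big} if it lies in the interior of the pseudoeffective cone. The dual of that cone is $\Nef^p(X)$. Its interior $\Amp^p(X)$ contains all products of $p$ ample divisor classes \cite{FL17}.

For $E\in K(X)$ let $\tau_p(E)\in N_p(X)$ be the $p$-dimensional component of $\ch(E)\Todd_X$, so that $\deg_\alpha(E)=\alpha\cdot\tau_p(E)$ for $\alpha\in N^p(X)$. By Grothendieck--Riemann--Roch, $\tau_p$ commutes with finite push-forward. For $(\beta,\alpha)\in\Amp^d(X)\times\Amp^{d-1}(X)$, slope-(semi)stability of pure $d$-dimensional sheaves refers to $\mu^\alpha_\beta=\deg_\alpha/\deg_\beta$. Given any degree system beginning with $(\beta,\alpha)$, slope-stable sheaves are stable and semistable sheaves are slope-semistable.

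For a sheaf $E$ of dimension at most $d$ we set
\[
\mu^\alpha_{\min}(E)=\sup\{c\in\R \mid \deg_\alpha(F)\ge c\deg_{h^d}(F)\text{ for all quotients }F\text{ of }E\}.
\]
This is $+\infty$ if $\dim E<d$. Otherwise it is the smallest Harder--Narasimhan slope, for $\mu^\alpha_{h^d}$, of the maximal pure $d$-dimensional quotient of $E$, see \cite[Section 2.3]{MPT}. It is then a finite concave function of $\alpha\in\Amp^{d-1}(X)$, and hence continuous.

\begin{lem}\label{lem:mumin}
For sheaves of dimension at most $d$ the following hold.
\begin{enumerate}
\item If $E'\to E\to E''\to0$ is exact, then
\[\min\{\mu^\alpha_{\min}(E'),\mu^\alpha_{\min}(E'')\}\le\mu^\alpha_{\min}(E)\le\mu^\alpha_{\min}(E'').\]
\item For $\alpha$ in a compact set there is a constant $C$, independent of $E$, with $\mu^\alpha_{\min}(E(-1))\ge\mu^\alpha_{\min}(E)-C$.
\end{enumerate}
\end{lem}
\begin{proof}
A quotient of $E$ is an extension of a quotient of $E''$ by a quotient of $E'$, which gives (1). For (2) use $\deg_\alpha F(-1)=\deg_\alpha F-\deg_{h\alpha}F$ and choose $C$ such that $Ch^d-h\alpha$ is nef.
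\end{proof}

\subsection{Boundedness}
\begin{defi}
We let $\Bnd(X)$ be the open set of those classes in $\Amp^{d-1}(X)$ which have a neighbourhood $U$ with the following property. For every $d$-dimensional numerical class $\gamma$ and every $c\in\R$, the pure sheaves $E$ of class $\gamma$ with $\mu^\alpha_{\min}(E)\ge-c$ for some $\alpha\in U$ form a bounded set.
\end{defi}

For $\beta$ in a compact subset of $\Amp^d(X)$, the functions $\deg_\beta$ and $\deg_{h^d}$ are uniformly comparable on $d$-dimensional sheaves. Therefore $\BSS(K,\gamma)$ holds for all $\gamma$ and all compact $K\subset\Amp^d(X)\times\Bnd(X)$.

We will use the following known results.
\begin{itemize}
\item[(B)] Pure $d$-dimensional sheaves with a fixed Hilbert polynomial and with $\mu^{h^{d-1}}_{\min}$ bounded below, or equivalently with maximal slope bounded above, form a bounded set; \cite[Theorem 3.3.7]{HL}, \cite[Theorem 4.4]{Lan04}.
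\item[(L)] A slope-semistable sheaf over the generic point of a discrete valuation ring has a flat extension with slope-semistable special fibre; \cite{Langton}, \cite[Theorem 2.B.1]{HL}, \cite[Section 4.2]{MPT}. We need this only for rational $(\beta,\alpha)$ and the ring $\cO_{\mathbb A^1,0}$.
\item[(Bo)] Let $A_1,\ldots,A_{n-1}$ be nef $\Q$-divisors with numerically non-trivial product on a smooth projective $n$-fold. If a torsion-free sheaf $G$ is strongly slope-semistable for $A_1\cdots A_{n-1}$, then $\Delta(G)A_2\cdots A_{n-1}\ge0$, where $\Delta(G)=c_1(G)^2-2\rk(G)\ch_2(G)$; \cite[Theorem 3.2]{Lan04}.
\end{itemize}
Here ``strongly'' means that all Frobenius pull-backs are semistable as well. It is an empty condition in characteristic zero, and it is automatic for an ample polarization when the tangent bundle is globally generated \cite[Theorem 2.1]{MR83}.

\subsection{Hodge--Riemann pairs}
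Let $Y$ be smooth and projective of dimension $d$, let $\alpha\in\Amp^{d-1}(Y)$ and $\eta\in\Nef^{d-2}(Y)$. We call $(\alpha,\eta)$ a \emph{weak Hodge--Riemann pair} if $D\mapsto D^2\eta$ is negative semidefinite on $\alpha^\perp\subset N^1(Y)$. As in \cite{PRT25}, it is a \emph{Hodge--Riemann pair} if $\eta\in\Amp^{d-2}(Y)$ and this form is negative definite. The latter condition is open.

For $\nu\in\N^m$ put $\P^\nu=\P^{\nu_1}\times\cdots\times\P^{\nu_m}$, with hyperplane classes $x_i$. If $|\nu|=d$, let $\pi\colon(\P^1)^d\to\P^\nu$ be the quotient by $S_{\nu_1}\times\cdots\times S_{\nu_m}$. The hyperplane classes $y_1,\ldots,y_d$ of $(\P^1)^d$ fall into blocks of sizes $\nu_i$, and $\pi^*x_i$ is the sum of the $i$-th block.

\begin{lem}\label{lem:cover}
A pair $(\alpha,\eta)$ on $\P^\nu$ is a (weak) Hodge--Riemann pair if and only if $(\pi^*\alpha,\pi^*\eta)$ is one.
\end{lem}
\begin{proof}
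A class is nef or ample exactly when its pull-back is. For the form defined by $\pi^*\eta$, the space $N^1((\P^1)^d)$ is the orthogonal sum of $\pi^*N^1(\P^\nu)$ and of the spaces $V_i$ of classes $\sum v_sy_s$ supported in the $i$-th block with $\sum v_s=0$. Each $V_i$ lies in $(\pi^*\alpha)^\perp$. On $V_i$ the form equals $-b\sum v_s^2$, where $b=y_sy_t\pi^*\eta$ for $s\neq t$ in that block. We have $b\ge0$, and $b>0$ if $\eta$ is ample.
\end{proof}

\section{The index property}\label{sec:index}

From now on $\P=(\P^N)^m$ with $N\ge d$, polarized by $h=x_1+\cdots+x_m$. A \emph{coordinate subvariety} is a product of coordinate linear subspaces, and so is isomorphic to some $\P^\nu$. For $p\le d$ we identify $N^p(\P)$ with the space of forms of degree $p$ in $x_1,\ldots,x_m$. The classes $[\P^\nu]$ with $|\nu|=p$ generate the pseudoeffective cone and are dual to the monomials. A form is therefore nef, respectively ample, if all its coefficients are non-negative, respectively positive.

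\begin{defi}
Let $P$ and $R$ be non-zero forms of degrees $d-1$ and $d-2$ with non-negative coefficients. We call $(P,R)$ an \emph{index pair} if \eqref{eq:index} holds for all ample $L=(L_1,\ldots,L_m)$ on $(\P^1)^d$. We let $\cI$ be the set of forms $P$ with the index property. We let $\cH$ be the set of $P\in\Amp^{d-1}(\P)$ for which there is an $R\in\Amp^{d-2}(\P)$ such that $(P,R)$ restricts to a Hodge--Riemann pair on every $\P^\nu$ with $|\nu|=d$.
\end{defi}

The set $\cH$ is open and semialgebraic. It is essential that the same $R$ serves for all $\nu$.

\begin{lem}\label{lem:linear}
Let $P$ and $R$ be as in the definition.
\begin{enumerate}
\item If $P$ has positive coefficients, then $(P,R)$ is an index pair if and only if it restricts to a weak Hodge--Riemann pair on every $\P^\nu$ with $|\nu|=d$.
\item If $(P,R)$ is an index pair, then $(P(L),R(L))$ is a Hodge--Riemann pair for all ample $L$ on $(\P^1)^d$.
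\end{enumerate}
\end{lem}
\begin{proof}
Write $L_i=\sum_sp_{s,i}y_s$ with vectors $p_1,\ldots,p_d\in\R^m_{\ge0}\setminus\{0\}$. The $L_i$ are all ample exactly when these vectors have positive entries. Set $a_s=y_sP(L)$ and $b_{st}=y_sy_tR(L)$. The $a_s$ are positive if $L$ is ample or if $P$ has positive coefficients. Since $y_s^2=0$, the number $a_s$ is independent of $p_s$ and linear in each of the other vectors. Similarly $b_{ss}=0$, and for $s\ne t$ the number $b_{st}$ is independent of $p_s,p_t$ and linear in each of the others.

Fix $s$. The classes $D=\sum v_ty_t$ with $DP(L)=0$ are parameterized by $(v_t)_{t\ne s}$, and eliminating $v_s$ gives
\begin{equation}\label{eq:linear}
a_s\,D^2R(L)=a_s\sum_{t,u\ne s}b_{tu}v_tv_u-2\Big(\sum_{t\ne s}a_tv_t\Big)\Big(\sum_{t\ne s}b_{st}v_t\Big).
\end{equation}
The right hand side is a quadratic form which depends linearly on $p_s$.

(1) By Lemma \ref{lem:cover}, the conditions on the $\P^\nu$ say that \eqref{eq:index} holds whenever all $p_s$ are standard basis vectors. Applying \eqref{eq:linear} for $s=1,\ldots,d$ in turn extends this to all $p_s$. The converse follows by continuity.

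(2) If all $p_s$ equal one positive vector, we are looking at a positive multiple of $(\sum v_s)^2-\sum v_s^2$ on the hyperplane $\sum v_s=0$, which is negative definite. Suppose that definiteness holds for positive vectors $p_1,\ldots,p_d$, and let $p'_s$ be another positive vector. Write $p'_s=\varepsilon p_s+p''_s$ with $\varepsilon>0$ and $p''_s$ positive. The form \eqref{eq:linear} for $p'_s$ is the sum of a negative definite and a negative semidefinite form. So we may replace the vectors one at a time by arbitrary positive ones.
\end{proof}

For $t\ge0$ we write $P_t=P(x_1+th,\ldots,x_m+th)$.

\begin{prop}\label{prop:index}
\begin{enumerate}
\item If $P\in\cI$ and $\ell_1,\ldots,\ell_m$ are linear forms with positive coefficients in $m'$ variables, then $P(\ell_1,\ldots,\ell_m)$ belongs to the set $\cH$ for $m'$ variables.
\item The set $\cI$ is closed in the space of non-zero forms. Its interior is $\cH$, and $\cH$ is dense in $\cI$.
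\item If $P\in\Amp^{d-1}(\P)\setminus\cI$, there are finitely many $d$-dimensional coordinate subvarieties $Y_i$ and classes $D_i\in N^1(Y_i)$ with $D_i\cdot P=0$ such that $\sum D_i^2$ is big in $N_{d-2}(\P)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) On each $\P^\nu$ the classes $\pi^*\ell_i$ are ample. Apply Lemmas \ref{lem:linear}(2) and \ref{lem:cover}.

(2) For fixed ample $L$, condition \eqref{eq:index} is closed in $(P,R)$, and we can normalize $R$ to have norm one. So $\cI$ is closed. It contains $\cH$ by Lemma \ref{lem:linear}(1). For $P\in\cI$ and $t>0$ we have $P_t\in\cH$ by (1), which gives density. The maps $P\mapsto P_t$ are linear automorphisms tending to the identity. Hence an interior point of $\cI$ equals $Q_t$ for some $Q\in\cI$ and $t>0$, and lies in $\cH$.

(3) Otherwise the convex cone formed by all such sums misses the big cone. A separating hyperplane gives a non-zero nef class $R$ with $D^2R\le0$ for all $D\in P^\perp$ on all $\P^\nu$. Then $P\in\cI$ by Lemma \ref{lem:linear}(1).
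\end{proof}

\begin{ex}\label{ex:lorentz}
Every non-zero dually Lorentzian form $P$ of degree $d-1$ has the index property. This includes products of non-negative linear forms and Schur and Schubert polynomials \cite{RSW}. We argue as \cite{PRT25} do for Schur polynomials. Let $R=\sum_i\partial P/\partial x_i$ and let $z$ be the hyperplane class of the last factor of $(\P^1)^d\times\P^1$. By \cite[Theorem 1.5]{RSW} the class $P(L_1+z,\ldots,L_m+z)=P(L)+zR(L)$ defines a form of signature $(+,-,\ldots,-)$. If $DP(L)=0$, then $D$ is orthogonal to the isotropic vector $z$, so its square $D^2R(L)$ is non-positive.
\end{ex}

\begin{ex}\label{ex:two}
Let $P=\sum_{j=0}^{d-1}a_jx_1^jx_2^{d-1-j}$ with all $a_j>0$, and put $\rho_j=\sqrt{a_{j-1}a_{j+1}}/a_j$. Let $J$ be the symmetric tridiagonal matrix of size $d-1$ with zero diagonal and with $\rho_1,\ldots,\rho_{d-2}$ next to it. Then
\[
P\in\cI\iff\text{the largest eigenvalue of $J$ is at most }2.
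\]
Indeed, write $R=\sum_{j=0}^{d-2} b_jx_1^jx_2^{d-2-j}$ and $b_{-1}=b_{d-1}=0$. On $\P^{j+1}\times\P^{d-1-j}$ the space $P^\perp$ is spanned by $a_{j+1}x_1-a_jx_2$. So the conditions of Lemma \ref{lem:linear}(1) are
\[a_{j+1}^2b_{j-1}-2a_ja_{j+1}b_j+a_j^2b_{j+1}\le0,\qquad 0\le j\le d-2.\]
With $b_j=u_j\sqrt{a_ja_{j+1}}$ they become $Ju\le2u$, and the Perron--Frobenius theorem gives the claim. For $d=3$ the criterion is $a_0a_2\le4a_1^2$, whereas $P$ is dually Lorentzian only for $a_0a_2\le a_1^2$. For $d=4$ it is $\rho_1^2+\rho_2^2\le4$.
\end{ex}

\section{A Bogomolov inequality}\label{sec:bog}

In this section $Y=\P^\nu$ with $|\nu|=d$, and we discard the factors with $\nu_i=0$. Slopes of torsion-free sheaves on $Y$ are the usual ones, $c_1\cdot\alpha/\rk$. For $\alpha\in\Amp^{d-1}(Y)$ consider the ample class $A_\alpha=\sum_i\nu_ix_i/(\alpha\cdot x_i)$. Intersecting with the $x_i$ shows that $A_\alpha^{d-1}$ is a positive multiple of $\alpha$. In particular $(\alpha,A_\alpha^{d-2})$ is a Hodge--Riemann pair which depends continuously on $\alpha$.

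\begin{prop}\label{prop:bog}
Let $(\alpha,\eta)$ be a weak Hodge--Riemann pair on $Y$ with $\alpha$ rational. Then $\Delta(G)\eta\ge0$ for every $\alpha$-semistable torsion-free sheaf $G$.
\end{prop}
\begin{proof}
Pull-back by the flat Galois cover $\pi$ preserves torsion-freeness and semistability. By Lemma \ref{lem:cover} we may thus assume $Y=(\P^1)^d$. Note that $G$ is strongly semistable.

Put $a_s=\alpha y_s$ and $\eta y_sy_t=a_sa_t\beta_{st}$. The matrix $(\beta_{st})$ determines $\eta$, has zero diagonal, and is negative semidefinite on vectors with coordinate sum zero. Hence $\frac12(\beta_{sd}+\beta_{td}-\beta_{st})$ is the Gram matrix of vectors $q_s$ in a Euclidean space, and $\beta_{st}=\|q_s-q_t\|^2$; this is Schoenberg's observation \cite{Sch35}. The inequality to be proved is linear and closed in $\eta$. So we may assume that
\[
\eta y_sy_t=a_sa_t(q_s-q_t)^2\quad\text{with }q_1,\ldots,q_d\in\Q.
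\]

Let $S$ be the square of an elliptic curve, with fibre classes $f_1,f_2$ and diagonal $\delta$. The classes $n(q)=q(q-1)f_1+(1-q)f_2+q\delta$ satisfy $n(q)n(q')=(q-q')^2$ and $f_1n(q)=1$, so they are nef. Set $u_s=a_sn(q_s)$. On $Y\times S$ consider the products of nef $\Q$-divisors
\[
\zeta=\prod_{s=1}^d(y_s+u_s),\qquad\Gamma=f_1\zeta.
\]
We have $\zeta y_sy_t=u_su_t$ for $s\ne t$ and $\Gamma y_s=f_1u_s=a_s$. For the projection $\pr$ to $Y$ this means $\pr_*\zeta=\eta$ and $\pr_*\Gamma=\alpha$.

We claim that $\pr^*G$ is $\Gamma$-semistable. Let $F$ be a non-zero subsheaf and write $c_1(F)=A+B$, with $A$ coming from $Y$ and $B$ from $S$. Restriction to a general $Y\times\{z\}$ shows that $A$ is the first Chern class of a subsheaf of $G$ of rank $\rk F$. Restriction to a general $\{y\}\times S$ shows that $B$ is the first Chern class of a subsheaf of a trivial bundle, so $-B$ is effective. Hence $c_1(F)\Gamma\le A\alpha\le\rk(F)c_1(G)\alpha/\rk(G)$, as claimed. The same argument applies to the Frobenius pull-backs of $G$. Now (Bo) gives $\Delta(G)\eta=\Delta(\pr^*G)\zeta\ge0$.
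\end{proof}

For a non-zero torsion-free sheaf $G$ on $Y$, let $|G|_\alpha$ be the largest absolute value of its Harder--Narasimhan slopes with respect to $\alpha$.

\begin{cor}\label{cor:estimate}
Given $r$ and a compact set of Hodge--Riemann pairs on $Y$, there are $C,\varepsilon>0$ with the following property. If $(\alpha,\eta)$ lies in this set, $\alpha$ is rational, and $G$ is torsion-free of rank at most $r$ with Harder--Narasimhan factors $F_i$ for $\alpha$, then
\[
\ch_2(G)\eta\le C|G|_\alpha^2-\varepsilon\|\ch_2(G)\|-\varepsilon\sum_i\|c_1(F_i)\|^2.
\]
\end{cor}
\begin{proof}
By openness and compactness there are $\delta,\varepsilon',C'>0$ such that, whenever $\|\xi\|\le\delta$, the pair $(\alpha,\eta+\xi)$ is a Hodge--Riemann pair and $D^2(\eta+\xi)\le C'(D\alpha)^2-\varepsilon'\|D\|^2$ for all $D$. By Proposition \ref{prop:bog},
\[
\ch_2(G)(\eta+\xi)\le\sum_i\frac{c_1(F_i)^2(\eta+\xi)}{2\rk F_i}\le\frac{C'r}2|G|^2_\alpha-\frac{\varepsilon'}{2r}\sum_i\|c_1(F_i)\|^2.
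\]
Take the maximum over $\xi$.
\end{proof}

The next lemma is a quantitative form of the usual change of polarization argument, cf. \cite{GT17,GRT16}.

\begin{lem}\label{lem:change}
Given $r$ and a compact set $K\subset\Amp^{d-1}(Y)$, there is a constant $C$ such that
\[|G|_{\alpha'}\le C\big(|G|_\alpha+\|\ch_2(G)\|^{1/2}\big)\]
for all rational $\alpha,\alpha'\in K$ and all torsion-free $G$ of rank at most $r$.
\end{lem}
\begin{proof}
We may assume that $K$ is convex. Set $\alpha_t=(1-t)\alpha+t\alpha'$, $\phi(t)=|G|_{\alpha_t}$ and $M=\|\ch_2(G)\|^{1/2}$. The function $\phi$ is the supremum of the slopes of subsheaves and of the negatives of the slopes of torsion-free quotients. These are affine in $t$, so $\phi$ is convex and continuous on a neighbourhood of $[0,1]$. At a rational $t\in[0,1]$ the supremum is attained by the first or the last Harder--Narasimhan factor $F$. Corollary \ref{cor:estimate} for the pairs $(\alpha_t,A_{\alpha_t}^{d-2})$ gives $\|c_1(F)\|\le C_1(\phi(t)+M)$. So $\phi$ has a supporting line at $t$ of slope at most $C_2(\phi(t)+M)$, with $C_2$ depending only on $K$ and $r$. By convexity and continuity $\phi'\le C_2(\phi+M)$ almost everywhere. Therefore $\phi(1)+M\le e^{C_2}(\phi(0)+M)$.
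\end{proof}

\section{A boundedness criterion}\label{sec:bounded}

\subsection{The case of products of projective spaces}

Degeneration to coordinate subspaces is a classical tool for Hilbert schemes \cite{Har66}. We combine it with Langton's theorem.

\begin{lem}\label{lem:degenerate}
Let $\alpha\in\Amp^{d-1}(\P)$ be rational and let $E$ be a pure $d$-dimensional sheaf on $\P$. There is a pure sheaf $E_0$ of the same numerical class, supported on a union of $d$-dimensional coordinate subvarieties, such that
\[
\mu^\alpha_{\min}(E_0)=\mu^\alpha_{\min}(E),\qquad \mu^{h^{d-1}}_{\min}(E_0)\le\mu^{h^{d-1}}_{\min}(E).
\]
\end{lem}
\begin{proof}
By Lemma \ref{lem:mumin}(1) it suffices to treat the Harder--Narasimhan factors of $E$ for $(h^d,\alpha)$ and to take the direct sum of the results. So let $E$ be slope-semistable.

Let $\lambda$ be a one-parameter subgroup of the diagonal torus $T$ of $\P$. The sheaves $\lambda(t)_*E$, $t\ne0$, are slope-semistable, since $T$ acts trivially on numerical classes. So is the generic member of this family. By (L) it has a flat limit $E_1$ at $t=0$ which is slope-semistable. Flatness implies that $\Supp E_1$ is the fibre over $0$ of the closure of $\{(\lambda(t)x,t)\mid x\in\Supp E,\ t\ne0\}$. Hence it is invariant under $\lambda$, and under every subgroup of $T$ which preserves $\Supp E$. By properness of the Quot scheme, each quotient of $E$ specializes to a quotient of $E_1$ of the same numerical class. Thus $\mu^{h^{d-1}}_{\min}(E_1)\le\mu^{h^{d-1}}_{\min}(E)$.

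Repeat this for finitely many one-parameter subgroups generating $T$. The support of the last sheaf is $T$-invariant and of pure dimension $d$.
\end{proof}

\begin{thm}\label{thm:boundedP}
We have $\cH\subset\Bnd(\P)$.
\end{thm}
\begin{proof}
Around a given point of $\cH$ choose a closed ball $K$ and a class $\eta$ such that $(\alpha,\eta)$ restricts to a Hodge--Riemann pair on every $\P^\nu$ for all $\alpha\in K$. Fix $\gamma$ and $c$. Let $E$ be pure of class $\gamma$ with $\mu^\alpha_{\min}(E)\ge-c$ for some $\alpha$ in the interior of $K$. By continuity we may assume $\alpha$ rational, after replacing $c$ by $c+1$. Below, ``bounded'' means bounded in terms of $K,\eta,\gamma,c$. By (B) it is enough to bound $\mu^{h^{d-1}}_{\min}(E)$ from below. By Lemma \ref{lem:degenerate} we may assume that the components of $\Supp E$ are coordinate subvarieties.

Let $Y$ be such a component, with ideal sheaf $I_Y$. Let $G$ be the quotient of $E/I_YE$ by its torsion as an $\cO_Y$-module; it is non-zero by Nakayama's lemma. Let $E'$ be the kernel of $E\to G$. Since $I_Y(1)$ is globally generated, there is a map $E(-1)^{\oplus a}\to E'$ with image $I_YE$, whose cokernel has dimension less than $d$. By Lemma \ref{lem:mumin} both $\mu^\alpha_{\min}(G)$ and $\mu^\alpha_{\min}(E')$ are bounded below. We repeat the construction with $E'$, which is pure or zero. After at most $\deg_{h^d}(\gamma)$ steps we obtain a filtration of $E$ whose factors $G_j$ are torsion-free sheaves of bounded rank on coordinate subvarieties $Y_j$, with $\mu^\alpha_{\min}(G_j)$ bounded below.

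For sheaves on $Y_j$ the slope $\mu^\alpha_{h^d}$ is an increasing affine function of the usual slope, and the coefficients of this function and of its inverse are bounded. So the Harder--Narasimhan slopes of all $G_j$ are bounded below. Since $\sum_j\deg_\alpha G_j=\deg_\alpha\gamma$, they are also bounded above. Hence $|G_j|_\alpha$ is bounded. Now Corollary \ref{cor:estimate} gives constants $C,\varepsilon>0$ with
\begin{align*}
\deg_\eta\gamma&=\sum_j\eta\cdot\big(\ch_2(G_j)+c_1(G_j)\Todd_1(Y_j)+\rk(G_j)\Todd_2(Y_j)\big)\\
&\le\sum_j\big(C+C\|c_1(G_j)\|-\varepsilon\|c_1(G_j)\|^2-\varepsilon\|\ch_2(G_j)\|\big).
\end{align*}
The left hand side is fixed, so every $\|\ch_2(G_j)\|$ is bounded. By Lemma \ref{lem:change} every $|G_j|_{h^{d-1}}$ is bounded. Lemma \ref{lem:mumin}(1) now bounds $\mu^{h^{d-1}}_{\min}(E)$ from below.
\end{proof}

\subsection{The general case}

\begin{thm}\label{thm:boundedX}
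If $P$ has the index property, then $P(L_1,\ldots,L_m)\in\Bnd(X)$ for every smooth projective variety $X$ and all $L_i\in\Amp^1(X)$.
\end{thm}
\begin{proof}
We first apply the splitting principle in its finite form. Choose finitely many vector bundles whose classes $\ch_{d-1}$ span $N^{d-1}(X)$, and let $Z\to X$ be the fibre product of their flag bundles. If the fibres have positive dimension, a general hypersurface of large degree in $Z$ is smooth and connected and contains no component of any fibre, cf. \cite[Lemma 3.1]{KV04}. Iterating, we get a finite surjective, hence flat, morphism $f\colon X'\to X$ from a smooth projective variety such that all classes in $f^*N^{d-1}(X)$ are polynomials in divisor classes.

Choose very ample classes $M_1,\ldots,M_{m'}$ on $X'$ which span $N^1(X')$ and generate a cone containing every $f^*L_i$ in its interior. Then $f^*L_i=\ell_i(M_1,\ldots,M_{m'})$ for linear forms $\ell_i$ with positive coefficients. The $M_j$ define an embedding $\iota\colon X'\to\P'=(\P^N)^{m'}$ with $N\ge d$. By Proposition \ref{prop:index}(1) and Theorem \ref{thm:boundedP}, the class $P'=P(\ell_1,\ldots,\ell_m)$ lies in $\Bnd(\P')$. Choose a linear map $s\colon N^{d-1}(X)\to N^{d-1}(\P')$ with $\iota^*s=f^*$, and put $\alpha'=P'+s(\alpha-P(L))$. Then $\iota^*\alpha'=f^*\alpha$. For $\alpha$ in a small compact neighbourhood $U$ of $P(L)$, the class $\alpha'$ stays in a compact subset of $\Bnd(\P')$.

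Let $E$ be pure of class $\gamma$ with $\mu^\alpha_{\min}(E)\ge-c$ for some $\alpha\in U$. The sheaf $E'=\iota_*f^*E$ is pure, and its numerical class depends only on $\gamma$. Fix $a\ge0$ such that $(f_*\cO_{X'})(a)$ is globally generated. If $F$ is a quotient of $f^*E$, then $f_*F$ is a quotient of $E\otimes f_*\cO_{X'}$, and hence of a sum of copies of $E(-a)$. By Lemma \ref{lem:mumin},
\[
\deg_{\alpha'}(\iota_*F)=\deg_\alpha(f_*F)\ge-c'\deg_{h^d}(f_*F)
\]
with $c'$ independent of $E$, $F$ and $\alpha$. The multiplicities of $f_*F$ and $\iota_*F$ are uniformly comparable, so $\mu^{\alpha'}_{\min}(E')$ is bounded below. Thus the sheaves $E'$ form a bounded set, and all $f^*E$ are quotients of one sheaf $V$. Then all $E$ are quotients of $f_*V\otimes(f_*\cO_{X'})^\vee$. Having a fixed Hilbert polynomial, they form a bounded set.
\end{proof}

\section{Unbounded families of stable sheaves}\label{sec:unbounded}

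In this section $X$ is a smooth projective toric variety, and a \emph{stratum} is the closure of a torus orbit. The strata generate the Chow groups and the pseudoeffective cones, and rational and numerical equivalence agree, see \cite[Chapter 5]{Ful93}. In particular a class $z\in K(X)$ is determined by the $\tau_p(z)$, and its highest non-zero component is integral. We omit push-forwards from strata to $X$ in the notation.

\begin{defi}
A class $\alpha\in\Amp^{d-1}(X)$ is \emph{wild} if there are finitely many $d$-dimensional strata $Y_i$, not necessarily distinct, and classes $D_i\in N^1(Y_i)$ with $D_i\alpha=0$ such that $\sum D_i^2$ is big in $N_{d-2}(X)$.
\end{defi}

The sum of the line bundles of classes close to $\pm kD_i$ has bounded $\alpha$-slopes, and its class $\tau_{d-2}$ grows like $k^2\sum D_i^2$. We first remove this excess, together with all lower terms, by passing to subsheaves. Then we glue the summands into a stable sheaf. Let $l$ be five times the number of strata of $X$.

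\begin{lem}\label{lem:correct}
Let $Y_1,\ldots,Y_r$ be a list of $d$-dimensional strata in which each one occurs at least $l$ times. Let $w>0$ and $c$ be integers, and let $W_i\in|\cO_{Y_i}(w)|$ be smooth divisors containing no stratum. Let $D_{i,k}$, $k\in\N$, be divisors on $Y_i$ of class $kD_i+O(1)$. Assume that $\sum_iD_{i,k}=0$ in $N_{d-1}(X)$ and that $\sum_iD_i^2$ is big. Then for $k\gg0$ there are subsheaves $G_i\subset\cO_{Y_i}(D_{i,k})$, with quotients of dimension at most $d-2$, which admit non-zero maps $G_i\to\cO_{W_i}(c)$ and satisfy
\[
\sum_i[G_i]=\sum_i[\cO_{Y_i}]\quad\text{in }K(X).
\]
\end{lem}
\begin{proof}
Choose a positive integer $b=O(k)$ such that every $\cO_{Y_i}(b+c)\otimes\cO(-D_{i,k})$ is globally generated. Take general $B_i\in|\cO_{Y_i}(b)|$ and put $G'_i=I_{W_i\cap B_i}\otimes\cO_{Y_i}(D_{i,k})$. This sheaf surjects onto $\cO_{W_i}(-b)\otimes\cO(D_{i,k})$, so it has a non-zero map to $\cO_{W_i}(c)$. On $Y_i$ we have $\ch_1(G'_i)=D_{i,k}$, $\ch_2(G'_i)=\frac12k^2D_i^2+O(k)$ and $\ch_j(G'_i)=O(k^j)$.

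Let $e\ge k^2$ be a power of $k$. Say that a class $z\in K(X)$, depending on $k$, has \emph{type} $(q,e)$ if $\tau_p(z)=0$ for $p>q$, if $\tau_q(z)/e$ tends to a big class as $k\to\infty$, and if
\[
\tau_{q-1}(z)=o(e^2),\qquad\tau_{q-j}(z)=O(e^{j+1})\quad\text{for all }j.
\]
The class $z_0=\sum_i([G'_i]-[\cO_{Y_i}])$ has type $(d-2,k^2)$. We will write it as $\sum_i[G'_i]\cdot[\cO_{Z_i}]$, with products taken in $K(Y_i)$. Here each $Z_i\subset Y_i$ will be empty or a complete intersection of codimension at least two meeting $W_i\cap B_i$ properly.

Suppose that $z$ has type $(q,e)$ with $q\le d-2$. Let $\omega=\sum_Yh^{d-q}[Y]$, summed over the $d$-dimensional strata. Put $a=\lfloor\varepsilon e\rfloor$, where $\varepsilon>0$ is so small that $(\tau_q(z)-a\omega)/e$ still has a big limit. For $k\gg0$ we can write
\[
\tau_q(z)=a\omega+\sum_Vn_V[V],\qquad n_V\in\N,\quad n_V=O(e),
\]
where $V$ runs over the $q$-dimensional strata. Indeed, there is such an expression with real coefficients which all tend to infinity. Rounding them down leaves a bounded integral class, which is an integral combination of the $[V]$ with bounded coefficients.

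We use two kinds of subschemes, and assign each of them to an index $i$ not used before.

(a) In each $d$-dimensional stratum $Y$ take a general complete intersection $Z_i\subset Y_i=Y$ of $d-q-1$ members of $|\cO_Y(1)|$ and one member of $|\cO_Y(a)|$. By the Koszul resolution the class $[G'_i][\cO_{Z_i}]$ has
\[
\tau_q=ah^{d-q}[Y],\qquad\tau_{q-1}=-\tfrac12a^2h^{d-q+1}[Y]+O(ek),\qquad\tau_{q-j}=O(e^{j+1}).
\]

(b) For each $V$ choose a $d$-dimensional stratum $Y\supset V$. In $Y$ the stratum $V$ is the transversal intersection of $d-q\ge2$ invariant divisors. Write $n_V$ as a sum of four squares. For each non-zero square $s^2$, let $Z_i\subset Y_i=Y$ be the complete intersection obtained by taking two of these divisors with multiplicity $s$. Since $s$ and $k$ are $O(e^{1/2})$, the class $[G'_i][\cO_{Z_i}]$ has $\tau_q=s^2[V]$ and $\tau_{q-j}=O(e^{1+j/2})$.

Subtract all these classes from $z$ and call the result $z'$. Then $\tau_q(z')=0$. If $q=0$, this means $z'=0$. If $q>0$, then $\tau_{q-1}(z')/e^2$ tends to $\frac12\varepsilon^2h\omega$. This class is big: an ample class on a toric variety is a positive combination of all invariant prime divisors, so $h\omega$ is a positive combination of all strata of dimension $q-1$. Moreover $\tau_{q-1-j}(z')=O(e^{j+2})$. Hence $z'$ has type $(q-1,e^2)$. Descending induction on $q$ gives the required expression for $z_0$, and it uses each stratum $Y$ at most $l$ times.

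Let $G_i$ be the kernel of $G'_i\to G'_i\otimes\cO_{Z_i}$. The complete intersections $Z_i$ and $W_i\cap B_i$ meet properly, so $G'_i$ and $\cO_{Z_i}$ are Tor-independent on $Y_i$. Therefore $[G_i]=[G'_i]-[G'_i][\cO_{Z_i}]$, which gives the stated equality. Finally $G_i=G'_i$ at the generic point of $W_i$, so the map to $\cO_{W_i}(c)$ remains non-zero.
\end{proof}

\begin{thm}\label{thm:wild}
Let $X$ be either $\P$ or a smooth projective toric variety of dimension $d$. Let $\alpha_0$ be wild and $\beta_0\in\Amp^d(X)$. There are a neighbourhood $U$ of $(\beta_0,\alpha_0)$ and a class $\gamma$ with the following property. For every $(\beta,\alpha)\in U$ there is a sequence of sheaves $E_k$ of class $\gamma$, slope-stable for $(\beta,\alpha)$, such that
\[\mu^{\alpha'}_{\min}(E_k)\to-\infty\]
for every $\alpha'\in\Amp^{d-1}(X)$ not proportional to $\alpha$. In particular the $E_k$ form an unbounded set, and for any such $\alpha'$ and any $\beta'$ almost all of them are slope-unstable for $(\beta',\alpha')$.
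\end{thm}
\begin{proof}
Bigness is an open condition. After doubling the list $(Y_i,D_i)_{1\le i\le r}$, adding small classes to it and perturbing, we may assume the following. The entries come in pairs $(Y,\pm D)$. Each $d$-dimensional stratum $Y$ occurs at least $l$ times, and the classes attached to it span $\alpha_0^\perp\subset N^1(Y)$. If $\dim X=d$, the $D_i$ are non-zero and pairwise distinct.

For $(\beta,\alpha)$ in a small compact neighbourhood $U$ of $(\beta_0,\alpha_0)$, replace $D_i$ by $D_i-\frac{D_i\alpha}{h\alpha[Y_i]}h$. The new classes have the same properties with respect to $\alpha$. Let $D_{i,k}$ be a lattice point nearest to $kD_i$, with opposite choices in each pair. Then $|D_{i,k}\alpha|$ is bounded independently of $k$ and of $(\beta,\alpha)\in U$. We will choose $w$, $W_i$ and $c$ independently of $k$ and $(\beta,\alpha)$, take the sheaves $G_i$ of Lemma \ref{lem:correct}, and construct a stable sheaf $E_k$ having each $G_i$ as a quotient.

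\smallskip
\emph{The case $X=\P$.} The existence of a wild class forces $m\ge2$, so $\dim\P>d$. Write $\mu=\mu^\alpha_\beta$. Choose $C>0$ such that on $U$ the class $C\beta-h\alpha$ is nef and $|\mu(\cO_{Y_i}(D_{i,k}))|\le C$ for all $i,k$. Then also $|\mu(G_i)|\le C$. Choose $w$ with $wh\alpha[Y_i]\ge5C\beta[Y_i]$ on $U$ for all $i$, and take general $W_i\in|\cO_{Y_i}(w)|$. We move each $Y_i$, together with all data on it, by a general element of $\mathrm{PGL}_{N+1}^m$. This changes no numerical class and makes the $Y_i$, and also the $W_i$, pairwise distinct.

Let $W=\bigcup W_i$, with its reduced structure. Cutting $\P$ by general hypersurfaces of large degree containing $W$ gives, by Bertini's theorem, an integral $d$-dimensional variety $Y_0\supset W$ different from the $Y_i$. Put
\[\gamma_t=[I_{W/Y_0}(t)]+\sum_{i=1}^r[\cO_{Y_i}].\]
The slope $\mu(\gamma_t)$ is an affine function of $t$ with leading coefficient in $(0,C]$. So we can fix $t\in\Z$ and shrink $U$ in such a way that $\gamma=\gamma_t$ satisfies $-4C<\mu(\gamma)<-C$ on $U$. Choose $c$ so negative that each $\cO_{W_i}(c)$ embeds in $\cO_W(t)$. Set $G_0=\cO_{Y_0}(t)$ and
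\[
E_k=\ker\big(G_0\oplus G_1\oplus\cdots\oplus G_r\to\cO_W(t)\big).
\]
This is a pure sheaf. It is an extension of $G_1\oplus\cdots\oplus G_r$ by $I_{W/Y_0}(t)$, so its class is $\gamma$.

Let $F\subset E_k$ satisfy $0<\deg_\beta F<\deg_\beta E_k$. Its support is $\bigcup_{i\in I}Y_i$ for a proper non-empty subset $I\subset\{0,\ldots,r\}$. Hence $F$ is contained in $F_I=E_k\cap\bigoplus_{i\in I}G_i$ with a quotient of smaller dimension, and $\mu(F)\le\mu(F_I)$. If $0\in I$, then $E_k/F_I=\bigoplus_{i\notin I}G_i$ has slope at least $-C>\mu(\gamma)$, so $\mu(F_I)<\mu(\gamma)$. If $0\notin I$, then $\deg_\alpha F_I=\sum_{i\in I}(\deg_\alpha G_i-\alpha[W_i])$, so $\mu(F_I)\le-4C<\mu(\gamma)$. Thus $E_k$ is slope-stable.

\smallskip
\emph{The case $\dim X=d$.} Now $\mu$ denotes the usual slope $c_1\alpha/\rk$. Let $C$ bound all $|D_{i,k}\alpha|$, and choose $w$ with $wh\alpha>Cr(r+1)$ on $U$. Take $c=0$ and all $W_i$ equal to one general $W\in|\cO(w)|$. Set $G_0=\cO_X$, $D_0=D_{0,k}=0$ and
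\[
E_k=\ker\big(G_0\oplus G_1\oplus\cdots\oplus G_r\to\cO_W\big).
\]
Its class is $\gamma=[\cO(-w)]+r[\cO_X]$, of slope $-wh\alpha/(r+1)$.

Suppose that $F\subset E_k$ has rank $s$ with $0<s\le r$ and $\mu(F)\ge\mu(\gamma)$. Call a set $I$ of $s$ indices a basis if $F\to\bigoplus_{i\in I}G_i$ is generically an isomorphism. For a basis $I$ the class $\sum_{i\in I}D_{i,k}-c_1(F)$ is effective and its $\alpha$-degree is bounded independently of $k$ and $F$. As $\alpha$ is ample, this class lies in a fixed bounded subset of $N^1(X)$. If there were two bases, then by the exchange lemma there would be two which differ in one element. Then some $D_{i,k}-D_{j,k}$ with $i\ne j$ would lie in a fixed bounded set, which is false for $k\gg0$ because $D_i\neq D_j$. So the generic fibre of $F$ has only one non-zero Pl\"ucker coordinate, and $F\subset\ker(\bigoplus_{i\in I}G_i\to\cO_W)$. This gives $\mu(F)\le C-wh\alpha/r<\mu(\gamma)$, a contradiction. Thus $E_k$ is slope-stable for $k\gg0$.

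\smallskip
Finally let $\alpha'$ not be proportional to $\alpha$. Then their restrictions to some $d$-dimensional stratum are not proportional. For $X=\P$ this holds because any two monomials of degree $d-1$ are joined by a chain in which consecutive terms divide a common monomial of degree $d$. Hence $D_i\alpha'<0$ for some $i$, and the quotient $G_i$ of $E_k$ has $\deg_{\alpha'}G_i\to-\infty$. On a bounded set of sheaves $\mu^{\alpha'}_{\min}$ is bounded below \cite[Section 3]{MPT}, so the $E_k$ are unbounded.
\end{proof}

\section{Moduli spaces and chamber structure}\label{sec:chambers}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $d\ge2$ and let $P(x_1,\ldots,x_m)$ be a non-zero form of degree $d-1$ with non-negative real coefficients. Over any algebraically closed field the following are equivalent.
\begin{enumerate}
\item $P$ has the index property.
\item For every smooth projective variety $X$ there is an open subset $U$ of $\Amp^{d-1}(X)$, containing $P(L_1,\ldots,L_m)$ for all real ample classes $L_i$, such that $\BSS(K,\gamma)$ holds for all compact $K\subset\Amp^d(X)\times U$ and all $d$-dimensional classes $\gamma$.
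\item $\BSS(\{(\beta,P(L_1,\ldots,L_m))\},\gamma)$ holds for every smooth projective variety $X$, all ample line bundles $L_i$, all $\beta\in\Amp^d(X)$ and all $d$-dimensional classes $\gamma$.
\item Statement (3) holds for $X=(\P^d)^m$.
\end{enumerate}
\end{thm}
\begin{proof}
Theorem \ref{thm:boundedX} gives (1)$\Rightarrow$(2) with $U=\Bnd(X)$, and (2)$\Rightarrow$(3)$\Rightarrow$(4) is clear. Suppose that $P\notin\cI$. Since $\cI$ is closed, $P_{1/q}\notin\cI$ for large integers $q$. With $L_i=qx_i+h$ on $(\P^d)^m$ we have $P(L)=q^{d-1}P_{1/q}$. This class is wild by Proposition \ref{prop:index}(3), so (4) fails by Theorem \ref{thm:wild}.
\end{proof}

\begin{cor}\label{cor:moduli}
Let $X$ be a smooth projective variety. There is a connected open set $U\subset\Amp^{d-1}(X)$ which contains $P(L_1,\ldots,L_m)$ for every $P$ with the index property and all real ample $L_i$, in particular all products $L_1\cdots L_{d-1}$, with the following properties. For every $d$-dimensional class $\gamma$ the parameter space
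\[\Amp^d(X)\times U\times\Amp^{d-2}(X)\times\cdots\times\Amp^0(X)\]
carries a rational locally finite chamber structure for the variation of semistability. At each of its points the stack of semistable sheaves of class $\gamma$ is of finite type, and in characteristic zero it has a proper good moduli space.
\end{cor}
\begin{proof}
For each $P$ the classes $P(L)$ form a connected set containing $h^{d-1}$. By Theorem \ref{thm:boundedX} they lie in the connected component $U$ of $\Bnd(X)$ which contains $h^{d-1}$. The assertions follow from \cite[Proposition 4.1, Theorem 5.1 and Proposition 6.6]{MPT}, whose boundedness hypotheses hold over $U$.
\end{proof}

Recall from \cite[Definition 6.1]{MPT} that a $K$-chamber structure for $\gamma$ consists of finitely many algebraic hypersurfaces such that two points of $K$ in the same component of their complement define the same semistable sheaves of class $\gamma$.

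\begin{thm}\label{thm:locus}
On $\P=(\P^N)^m$ with $N\ge d$ we have $\Bnd(\P)=\cH$. Moreover, for $(\beta,\alpha)\in\Amp^d(\P)\times\Amp^{d-1}(\P)$ the following are equivalent.
\begin{enumerate}
\item $\alpha\in\cH$.
\item $(\beta,\alpha)$ has a compact neighbourhood $K$ such that $\BSS(K,\gamma)$ holds for all $\gamma$.
\item $(\beta,\alpha)$ has a compact neighbourhood $K$ such that a $K$-chamber structure exists for all $\gamma$.
\end{enumerate}
\end{thm}
\begin{proof}
By Theorem \ref{thm:boundedP}, (1) implies $\alpha\in\Bnd(\P)$, which implies (2). By \cite[Section 6.1]{MPT}, (2) implies (3). If $\alpha\notin\cH$, then by Proposition \ref{prop:index} the interior of every neighbourhood $K$ contains a point $(\beta,\alpha_0)$ with $\alpha_0$ wild. For the class $\gamma$ of Theorem \ref{thm:wild}, the set of semistable sheaves is not constant on any non-empty open set near this point. So (3) fails.
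\end{proof}

\section{Multi-Gieseker semistability}\label{sec:multi}

Given ample line bundles $L_j$ and weights $\sigma_j>0$, multi-Gieseker semistability \cite{GRT16} is defined by the polynomial $\sum_j\sigma_j\chi(E\otimes L_j^t)$ in $t$. It corresponds to the degree system $\alpha_p=\sum_j\sigma_jL_j^p$. Sheaves which are slope-stable for $(\alpha_d,\alpha_{d-1})$ are multi-Gieseker stable. On toric varieties the numerical class of a sheaf determines its topological type in the sense of \cite{GRT16}.

\subsection{The case of pure sheaves}
For sheaves of dimension at most two boundedness always holds \cite{PRT24}. This is optimal.

\begin{cor}\label{cor:multi}
For every $d\ge3$ and all $\sigma_1,\sigma_2>0$ there are ample line bundles $L_1,L_2$ on $\P^d\times\P^d$ and a $d$-dimensional class $\gamma$ such that the multi-Gieseker stable sheaves of class $\gamma$ are unbounded.
\end{cor}
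\begin{proof}
In the notation of Example \ref{ex:two}, a form in $\cI$ with positive coefficients has all $\rho_j\le2$. Thus $\tilde a_j=2^{-j^2}a_j$ is log-concave, and $\tilde a_1^{\,d-1}\ge\tilde a_0^{\,d-2}\tilde a_{d-1}$. By Proposition \ref{prop:index}(2) this inequality holds on all of $\cI$. It fails for $\sigma_1x_1^{d-1}+\sigma_2x_2^{d-1}$. As in the proof of Theorem \ref{thm:main}, the class $\sigma_1L_1^{d-1}+\sigma_2L_2^{d-1}$ is then wild for suitable $L_1,L_2$, and Theorem \ref{thm:wild} applies.
\end{proof}

\begin{ex}
On $\P^3\times\P^3$ take $L_1=\cO(q,1)$, $L_2=\cO(1,q)$ with $q\ge1$, and $\sigma_1=\sigma_2=1$. Then $\alpha_2=(q^2+1)(x_1^2+x_2^2)+4qx_1x_2$, which has the index property exactly when $q^2+1\le8q$. So multi-Gieseker semistable three-dimensional sheaves are bounded in every numerical class if and only if $q\le7$.
\end{ex}

\subsection{The case of torsion-free sheaves}
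The sheaves above have reducible supports. We now show that boundedness also fails for torsion-free sheaves.

\begin{thm}\label{thm:toric}
For every $n\ge5$ there are a smooth projective toric $n$-fold $X$, ample line bundles $L_1,L_2$ and a class $\gamma$ of positive rank such that, for all $(\sigma_1,\sigma_2)$ near $(1,1)$, the multi-Gieseker stable sheaves of class $\gamma$ are unbounded. Different ratios $\sigma_1/\sigma_2$ near $1$ give different sets of semistable sheaves of class $\gamma$.
\end{thm}
\begin{proof}
We use the lattice $\Z^{n+1}/\Z(1,\ldots,1)$, with coordinates $v_0,\ldots,v_n$. For a proper non-empty subset $S\subset\{0,\ldots,n\}$ let $e_S$ be its indicator vector. For $a\ne b$ let $C_{ab}$ be the cone on which $v_a=\max v$ and $v_b=\min v$. It is the cone over the unit cube given by $v_a=1$, $v_b=0$ and $0\le v_s\le1$. Subdivide these cones by the zero sets of the functions
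\[
g_{ijc}(v)=\sum_{s=i}^j(v_s-\min v)-c(\max v-\min v),\qquad0\le i\le j\le n,\quad0\le c\le n,
\]
where $c$ is an integer. They are linear on each $C_{ab}$. Each cube is thereby cut along the hyperplanes where a sum of consecutive free coordinates is an integer. This is Stanley's unimodular triangulation \cite{Sta77}: in terms of partial sums it becomes the standard triangulation by the order of fractional parts. The resulting fan defines a smooth complete toric variety $X$. It is projective, since $\sum|g_{ijc}|+M(\max v-\min v)$ is strictly convex on the fan for $M\gg0$. Its rays are generated by the $e_S$; let $\Delta_S$ be the corresponding divisors. Because of the functions $g_{0nc}$, the divisors $\Delta_S$ and $\Delta_T$ can meet only if $|S|$ and $|T|$ differ by at most one.

The fan refines the two fans of $\P^n$ whose rays are the $e_S$ with $|S|=1$ and with $|S|=n$. Let $H_1,H_2$ be the pull-backs of the hyperplane classes. The curve class $\Gamma=H_1^{n-1}+H_2^{n-1}$ has degree one on $\Delta_S$ for $|S|\in\{1,n\}$ and degree zero on the other $\Delta_S$.

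Consider the Euclidean product with $\langle e_S,e_T\rangle=|S\cap T|-|S||T|/(n+1)$. For $|S|=j$ and $|T|=j+1$, the angle $\angle(e_S,e_T)$ is smallest when $S\subset T$. It is then the acute angle $\phi_j$ with
\[
\sin^2\phi_j=\frac{n+1}{(j+1)(n+1-j)},\qquad1\le j\le n-1.
\]
We have $\sum\phi_j>\pi$. Indeed, for $n=5$ the values of $\sin^2\phi_j$ are $\frac35,\frac12,\frac12,\frac35$. For $n\ge6$ the sum is at least $2(n-1)\sqrt{n+1}/(n+2)\ge\frac54\sqrt7$. So we can choose $0=\theta_1<\cdots<\theta_n=\pi$ with $\theta_{j+1}-\theta_j<\phi_j$. Put
\[
D_1=\sum_S\|e_S\|\cos(\theta_{|S|})\Delta_S,\qquad D_2=\sum_S\|e_S\|\sin(\theta_{|S|})\Delta_S.
\]
Then $D_1\Gamma=D_2\Gamma=0$. For every vector $u$ we have $\sum_S\langle u,e_S\rangle\Delta_S=0$ in $N^1(X)$. Squaring and summing over an orthonormal basis gives $\sum_{S,T}\langle e_S,e_T\rangle\Delta_S\Delta_T=0$. Subtracting this relation we find
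\[
D_1^2+D_2^2=\sum_{S\ne T}\|e_S\|\|e_T\|\big(\cos(\theta_{|S|}-\theta_{|T|})-\cos\angle(e_S,e_T)\big)\Delta_S\Delta_T.
\]
The coefficient is positive whenever $\Delta_S$ meets $\Delta_T$. Thus $D_1^2+D_2^2$ is a positive combination of all strata of codimension two, and so it is big.

Let $L_j=qH_j+h$ and $\alpha_0=L_1^{n-1}+L_2^{n-1}$. As $q\to\infty$ we have $q^{1-n}\alpha_0\to\Gamma$, so the classes $D_i-\frac{D_i\alpha_0}{h\alpha_0}h\in\alpha_0^\perp$ tend to $D_i$. Hence $\alpha_0$ is wild for $q\gg0$, and $L_1^{n-1}$, $L_2^{n-1}$ are then linearly independent. Both assertions follow from Theorem \ref{thm:wild} with $d=n$.
\end{proof}

By \cite{GRT16} there is no such example with $n\le3$. We leave open the case of torsion-free sheaves on fourfolds.

\begin{thebibliography}{GRT16}

\bibitem[FL17]{FL17} M.~Fulger and B.~Lehmann, \emph{Positive cones of dual cycle classes}, Algebr. Geom. \textbf{4} (2017), 1--28.

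\bibitem[Ful93]{Ful93} W.~Fulton, \emph{Introduction to toric varieties}, Ann. of Math. Stud., vol.~131, Princeton Univ. Press, 1993.

\bibitem[GRT16]{GRT16} D.~Greb, J.~Ross and M.~Toma, \emph{Variation of Gieseker moduli spaces via quiver GIT}, Geom. Topol. \textbf{20} (2016), 1539--1610.

\bibitem[GT17]{GT17} D.~Greb and M.~Toma, \emph{Compact moduli spaces for slope-semistable sheaves}, Algebr. Geom. \textbf{4} (2017), 40--78.

\bibitem[Har66]{Har66} R.~Hartshorne, \emph{Connectedness of the Hilbert scheme}, Publ. Math. IH\'ES \textbf{29} (1966), 5--48.

\bibitem[HL10]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[KV04]{KV04} A.~Kresch and A.~Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36} (2004), 188--192.

\bibitem[Lan04]{Lan04} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004), 251--276; addendum, \textbf{160} (2004), 1211--1213.

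\bibitem[Lan75]{Langton} S.~G. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975), 88--110.

\bibitem[Mar81]{Mar81} M.~Maruyama, \emph{On boundedness of families of torsion free sheaves}, J. Math. Kyoto Univ. \textbf{21} (1981), 673--701.

\bibitem[MW97]{MW97} K.~Matsuki and R.~Wentworth, \emph{Mumford--Thaddeus principle on the moduli space of vector bundles on an algebraic surface}, Internat. J. Math. \textbf{8} (1997), 97--148.

\bibitem[MPT24]{MPT} D.~M\'egy, M.~Pavel and M.~Toma, \emph{Semistability conditions defined by ample classes}, arXiv:2402.07758.

\bibitem[MR83]{MR83} V.~B. Mehta and A.~Ramanathan, \emph{Homogeneous bundles in characteristic $p$}, Algebraic geometry -- open problems (Ravello, 1982), Lecture Notes in Math., vol.~997, Springer, 1983, 315--320.

\bibitem[PRT24]{PRT24} M.~Pavel, J.~Ross and M.~Toma, \emph{Uniform boundedness of semistable pure sheaves on projective manifolds}, arXiv:2403.12855.

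\bibitem[PRT25]{PRT25} M.~Pavel, J.~Ross and M.~Toma, \emph{Generalized Bogomolov inequalities}, arXiv:2510.04663.

\bibitem[RSW23]{RSW} J.~Ross, H.~S\"uss and T.~Wannerer, \emph{Dually Lorentzian polynomials}, arXiv:2304.08399.

\bibitem[Sch00]{Sch00} A.~Schmitt, \emph{Walls for Gieseker semistability and the Mumford--Thaddeus principle for moduli spaces of sheaves over higher dimensional bases}, Comment. Math. Helv. \textbf{75} (2000), 216--231.

\bibitem[Sch35]{Sch35} I.~J. Schoenberg, \emph{Remarks to Maurice Fr\'echet's article ``Sur la d\'efinition axiomatique d'une classe d'espaces distanci\'es vectoriellement applicable sur l'espace de Hilbert''}, Ann. of Math. \textbf{36} (1935), 724--732.

\bibitem[Sim94]{Sim94} C.~T. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES \textbf{79} (1994), 47--129.

\bibitem[Sta77]{Sta77} R.~P. Stanley, \emph{Eulerian partitions of a unit hypercube}, Higher combinatorics (M.~Aigner, ed.), Reidel, 1977, p.~49.

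\end{thebibliography}
\end{document}
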